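\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\cut}[1]{\Vert #1\Vert_{\B}}

\begin{document}

\title[Metric Markov cotype and Banach lattices]
{Metric Markov cotype of $(q,2)$-concave operators and Lipschitz
extension into Banach lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For $2\le q<\infty$, we prove that a Banach lattice has metric Markov
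cotype $q$ if and only if it has Rademacher cotype $q$. This yields the
nonlinear form of Maurey's extension theorem for lattices: every
Lipschitz map from a subset of a Hilbert space, or of a Banach lattice
of type $2$, into a Banach lattice of cotype $2$ has a Lipschitz
extension to the whole space. Conversely, a Banach lattice of finite
cotype with this extension property has cotype $2$. The extension
theorem was known for $2$-uniformly convex targets and, since this
year, for $L^1$. Both directions rest on a variant of the $q$-concave
core of Delgado and S\'anchez P\'erez.
\end{abstract}

\maketitle

\section{Introduction}

Let $\M$ be a metric space and $E$ a Banach space. Denote by $e(\M,E)$
the infimum of the constants $K$ such that every Lipschitz map $f$ from
a subset of $\M$ into $E$ has an extension $g\colon\M\to E$ with
$\Lip(g)\le K\Lip(f)$. In the linear setting, Maurey \cite{maurey1}
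proved that every operator from a subspace of a space of type $2$ into a
space of cotype $2$ extends to the whole space. The search for a
Lipschitz counterpart goes back to Johnson and Lindenstrauss \cite{jl}.
Ball \cite{ball} introduced Markov type and cotype for this purpose and
showed that $e(\ell_2,E)<\infty$ if $E$ is $2$-uniformly convex, that
is, if its modulus of convexity has power type $2$. The domain was
allowed to be any $2$-uniformly smooth space in \cite{npss}. In the form
given to it by Mendel and Naor \cite{mn2}, Ball's theorem says that
$e(\M,E)<\infty$ whenever $\M$ has Markov type $q$ and $E$ is a dual
space with metric Markov cotype $q$.

This leaves the following \emph{problem:} For which targets of cotype
$2$ does Maurey's theorem hold for Lipschitz maps? And when does
Rademacher cotype imply metric Markov cotype? Some structure is needed,
since a construction of Kalton \cite{kalton} gives subspaces of $\ell_1$
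for which both conclusions fail, see \cite[Theorems 1.14 and
1.17]{mn2}. The case of $\ell_1$ itself, asked in \cite{ball} and in
\cite[Question 1.15]{mn2}, was answered affirmatively only this year
\cite{openai}. The same result for $L^1$ is announced in \cite{naor2} as
forthcoming work of Mendel and Naor, which we have not seen. These
theorems do not cover the Hardy space $H^1$, the Zygmund space $L\log L$
or the Lorentz spaces $L^{p,1}$ with $1<p<2$. All of these have cotype
$2$, but none is superreflexive or isomorphic to a complemented subspace
of an $L^1$-space.

In this paper we solve the problem for Banach lattices. Every Banach
lattice $F$ of cotype $q$ has metric Markov cotype $q$, and
$e(\M,F)<\infty$ for every $\M$ of Markov type $q$ (Corollary
\ref{COR: lattices}). In particular, Maurey's theorem holds for
Lipschitz maps from a lattice of type $2$ into a lattice of cotype $2$.
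This is a special case of Theorem \ref{THM: operators}, which concerns
$(q,2)$-concave operators on an arbitrary Banach lattice and also covers
the spaces with local unconditional structure (Corollary
\ref{COR: lust}). As a by-product we obtain the metric cotype inequality
of \cite{mn1} for lattices with the optimal scaling parameter
(Proposition \ref{PROP: metric cotype}).

Our main tool comes from the work of Delgado and S\'anchez P\'erez
\cite{ds}. They describe the optimal domain of a $q$-concave operator as
a \emph{$q$-concave core}, whose norm is a supremum over the
decompositions $|f|=(\sum|f_j|^q)^{1/q}$. Such a supremum turns an
inequality with a constant into an exact superadditivity property.
Related constructions appear in \cite{fj} and \cite{reisner}. We use
quadratic decompositions with an $\ell_q$-sum outside, since this is what
matches cotype $q$. From \cite{openai} we take the decomposition of a
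finite family into cuts, the smoothing of the cuts by the cubic
$3s^2-2s^3$ and the centering of the resulting martingale at the initial
point. The martingale is controlled there by the fourth power of a
Hilbert norm, which is available because the $\ell_1$-distance between
cuts is the square of a Hilbert distance. This fails in a general
lattice, and we show that the core provides a substitute.

The last section contains the converse results, for which the core is
used again. Metric Markov cotype $q$ is equivalent to cotype $q$ for
every Banach lattice. Among lattices of finite cotype, both are
equivalent to the extendability of $\frac2q$-H\"older maps from subsets
of $\ell_2$ (Theorem \ref{THM: characterization}), which was known for
the spaces $L^p$ with $1<p<\infty$, see \cite{naor1}. In particular, a
lattice $F$ of finite cotype satisfies $e(\ell_2,F)<\infty$ exactly when
it has cotype $2$ (Corollary \ref{COR: Maurey}). The assumption of finite
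cotype cannot be dropped here, as $\ell_\infty$ is injective. We do not
study the extension property of lattices without finite cotype.

\section{Preliminaries}

We collect here the definitions and the known theorems that are used
below. Scalars are real unless otherwise stated, and $2\le q<\infty$
throughout. For a random vector $V$ we write
$\Vert V\Vert_q=(\E\Vert V\Vert^q)^{1/q}$.

\subsection{Banach lattices}

Let $F$ be a Banach lattice and $0<u\in F$. The ideal $F_u$ generated by
$u$, with its order unit norm, is lattice isometric to a space
$C(\Omega)$, with $u$ corresponding to the function $1$. Expressions such
as $(\sum|x_j|^r)^{1/r}$ are computed pointwise in any such ideal
containing the $x_j$. They do not depend on the ideal and are preserved
by lattice homomorphisms. An identity or inequality between these
expressions holds in $F$ as soon as it holds in $\R$, see
\cite[\S\,1.d]{lt}.

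An operator $T\colon F\to E$ into a Banach space is
\emph{$(q,r)$-concave} if there is $C>0$ such that
$$
\Big(\sum_j\Vert Tx_j\Vert^q\Big)^{\frac1q}\le
C\,\Big\Vert\Big(\sum_j|x_j|^r\Big)^{\frac1r}\Big\Vert
$$
for every finite family $(x_j)\subset F$. The best constant is denoted
by $C_{q,r}(T)$, and by $C_{q,r}(F)$ if $T$ is the identity of $F$. As
usual, \emph{$r$-concave} means $(r,r)$-concave. A Banach space has
\emph{cotype $q$} if
$(\sum\Vert x_j\Vert^q)^{1/q}\le C\,\Vert\sum\varepsilon_jx_j\Vert_2$ for
some $C>0$ and all finite families, where the $\varepsilon_j$ are
independent random signs. It has \emph{finite cotype} if this holds for
some finite $q$.

\begin{remark}\label{REM: lattices}
The following facts are classical.
\begin{itemize}
\item[(a)] Every operator $T$ from a Banach lattice $F$ into a space $E$
of cotype $q$ is $(q,2)$-concave. Indeed, by a theorem of Maurey
\cite[Theorem 11.14]{djt}, every operator from a space $C(\Omega)$ into
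$E$ is $(q,2)$-summing, with a uniform bound in terms of its norm. It
suffices to apply this to the restriction of $T$ to $F_u$ for
$u=(\sum|x_j|^2)^{1/2}$.

\item[(b)] A Banach lattice has cotype $q$ if and only if it is
$(q,2)$-concave. One implication is (a). The other follows from
Khintchine's inequality
$(\sum|x_j|^2)^{1/2}\le\sqrt2\,\E|\sum\varepsilon_jx_j|$.

\item[(c)] A Banach lattice $F$ of finite cotype is $r$-concave for all
large $r$, see \cite[\S\,1.f]{lt}. As it does not contain $c_0$, it is
order continuous, hence Dedekind complete, and there is a norm one
projection of $F^{**}$ onto $F$, see \cite[\S\,1.a and Theorem
1.c.4]{lt}.
\end{itemize}
\end{remark}

\subsection{Markov type and metric Markov cotype}

By a \emph{chain} we mean a stationary reversible Markov chain
$(\xi_s)_{s\ge0}$ on a finite set $I$. Given a family $(x_i)_{i\in I}$ in
a metric space $(\M,d)$, put
$$
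D_s=\big(\E\,d(x_{\xi_s},x_{\xi_0})^q\big)^{\frac1q}.
$$
The space $\M$ has \emph{Markov type $q$} if there is $\tau>0$ such that
$D_t\le\tau\,t^{1/q}D_1$ for every chain, every family and every integer
$t\ge1$. It has \emph{metric Markov cotype $q$} if there is $N>0$ such
that, for the same data, one can find $(y_i)_{i\in I}\subset\M$ with
\begin{equation}\label{EQ: Markov cotype}
\E\,d(x_{\xi_0},y_{\xi_0})^q+t\,\E\,d(y_{\xi_0},y_{\xi_1})^q\le
\frac{N^q}{t}\sum_{s=1}^tD_s^q.
\end{equation}
The infima of these constants are denoted by $\tau_q(\M)$ and $N_q(\M)$.
If $J\colon E_0\to E$ and $P\colon E\to E_0$ are operators between Banach
spaces and $PJ$ is the identity, then clearly
\begin{equation}\label{EQ: complemented}
N_q(E_0)\le\Vert P\Vert\,\Vert J\Vert\,N_q(E).
\end{equation}

For $0<\alpha\le1$ we write $\M^{(\alpha)}$ for $\M$ with the metric
$d^\alpha$, so that the Lipschitz maps on $\M^{(\alpha)}$ are the
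$\alpha$-H\"older maps on $\M$. Ball \cite{ball} proved that
$\tau_2(\ell_2)=1$, which is the same as
$\tau_q\big(\ell_2^{(2/q)}\big)=1$. Every $2$-uniformly smooth space has
Markov type $2$ by \cite{npss}. This includes every Banach lattice of
type $2$, since such a lattice has an equivalent $2$-uniformly smooth
norm, see \cite[\S\,1.f]{lt}.

We use Ball's extension theorem in the following form, see
\cite[Theorem 1.11 and the discussion preceding Corollary 1.13]{mn2}.

\begin{theorem}[Ball, Mendel--Naor]\label{THM: Ball}
There is a universal constant $c$ with the following property. If $\M$
has Markov type $q$ and the Banach space $E$ has metric Markov cotype
$q$, then every Lipschitz map $f$ from a subset of $\M$ into $E$ has an
extension $g\colon\M\to E^{**}$ with
$\Lip(g)\le c\,\tau_q(\M)N_q(E)\Lip(f)$.
\end{theorem}

\section{The $(q,2)$-concave core of an operator}

Let $T\colon F\to E$ be a $(q,2)$-concave operator from a Banach lattice
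into a Banach space. For $x\in F$ we define
$$
\rho_T(x)=\sup\Big(\sum_j\Vert Tx_j\Vert^q\Big)^{\frac1q},
$$
the supremum being taken over the finite families $(x_j)\subset F$ with
$(\sum|x_j|^2)^{1/2}\le|x|$. Then
$\Vert Tx\Vert\le\rho_T(x)\le C_{q,2}(T)\Vert x\Vert$. For $q=2$ and $F$
a function space as in \cite{ds}, this is the norm of $x$ in the optimal
domain $2L^1(m_T)$ constructed there.

\begin{proposition}\label{PROP: core}
There are a Banach lattice $Z$, a lattice homomorphism $i\colon F\to Z$
with dense range and an operator $\widetilde T\colon Z\to E$ such that
$T=\widetilde T\circ i$, $\Vert\widetilde T\Vert\le1$,
$\Vert i(x)\Vert=\rho_T(x)$ for all $x\in F$, and
\begin{equation}\label{EQ: superadditive}
\sum_j\Vert x_j\Vert^q\le
\Big\Vert\Big(\sum_j|x_j|^2\Big)^{\frac12}\Big\Vert^q
\end{equation}
for every finite family $(x_j)\subset Z$.
\end{proposition}

\begin{proof}
The functional $\rho_T$ is homogeneous, and $\rho_T(x)\le\rho_T(y)$ if
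$|x|\le|y|$. To prove the triangle inequality, let
$(\sum|x_j|^2)^{1/2}\le|x+y|$ and identify the ideal generated by
$|x|+|y|\not=0$ with $C(\Omega)$. There $|x|+|y|=1$ and
$\sum x_j^2\le1$. Using pointwise products we can write
$x_j=x_j|x|+x_j|y|$, and the families $(x_j|x|)$ and $(x_j|y|)$ are
admissible for $\rho_T(x)$ and $\rho_T(y)$ respectively. Minkowski's
inequality gives
$(\sum\Vert Tx_j\Vert^q)^{1/q}\le\rho_T(x)+\rho_T(y)$. So $\rho_T$ is a
lattice seminorm.

Joining a family admissible for $x$ and a family admissible for $y$
produces a family admissible for $(|x|^2+|y|^2)^{1/2}$. Hence
\begin{equation}\label{EQ: rho}
\rho_T(x)^q+\rho_T(y)^q\le\rho_T\big((|x|^2+|y|^2)^{\frac12}\big)^q.
\end{equation}

Let $Z$ be the completion of the normed lattice $F/\ker\rho_T$ and $i$
the canonical map. Since $\Vert Tx\Vert\le\rho_T(x)$, the operator $T$
induces a contraction $\widetilde T$ on $Z$. By \eqref{EQ: rho},
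inequality \eqref{EQ: superadditive} holds for two vectors of $i(F)$. It
extends to two vectors of $Z$ by continuity, and to finite families by
induction.
\end{proof}

We call $Z$ the \emph{$(q,2)$-concave core} of $T$. If $T$ is the
identity of a $(q,2)$-concave lattice $F$, then $Z$ is $F$ with an
equivalent norm.

For the rest of this section we fix a Banach lattice $Z$ satisfying
\eqref{EQ: superadditive} and a finite family $(x_i)_{i\in I}$ in $Z$.
Let $\B$ be the collection of nonempty proper subsets of $I$, and put
$$
v=\bigwedge_{i\in I}x_i,\qquad
b_B=\Big(\bigwedge_{i\in B}x_i-\bigvee_{i\notin B}x_i\Big)^+\quad(B\in\B).
$$
For $i\in I$ let $z_i=(\chi_B(i))_{B\in\B}\in\{0,1\}^\B$, and for
$u\in\R^\B$ define
$$
R(u)=v+\sum_{B\in\B}u_Bb_B,\qquad
\cut{u}=\Big\Vert\sum_{B\in\B}|u_B|\,b_B\Big\Vert.
$$
Then $\cut{\cdot}$ is a lattice seminorm on $\R^\B$. Products and
functions of vectors of $\R^\B$ are always taken coordinatewise. Part
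(a) of the next lemma is the lattice form of the usual cut decomposition
in $\ell_1$, as it is used in \cite{openai}.

\begin{lemma}\label{LEM: cuts}
The following statements hold:
\begin{itemize}
\item[(a)] $R(z_i)=x_i$ and $\cut{z_i-z_j}=\Vert x_i-x_j\Vert$ for all
$i,j\in I$, and $\Vert R(u)-R(u')\Vert\le\cut{u-u'}$ for all
$u,u'\in\R^\B$.

\item[(b)] $\sum_k\cut{u_k}^q\le\cut{(\sum_ku_k^2)^{1/2}}^q$ for every
finite family $(u_k)\subset\R^\B$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Suppose first that the $x_i$ are real numbers, with distinct values
$\alpha_1<\dots<\alpha_m$. Then $b_B=\alpha_{l+1}-\alpha_l$ if
$B=\{i:x_i\ge\alpha_{l+1}\}$ for some $1\le l<m$, and $b_B=0$ for all
other $B$. It follows that
$$
x_i=v+\sum_B\chi_B(i)\,b_B,\qquad
|x_i-x_j|=\sum_B|\chi_B(i)-\chi_B(j)|\,b_B.
$$
These identities hold in $\R$, so they hold in $Z$. The last assertion
follows from $b_B\ge0$.

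(b) Let $w_k=\sum_B|u_{k,B}|\,b_B$. The triangle inequality in $\ell_2$,
applied pointwise, gives
$$
\Big(\sum_kw_k^2\Big)^{\frac12}\le
\sum_B\Big(\sum_ku_{k,B}^2\Big)^{\frac12}b_B.
$$
Now apply \eqref{EQ: superadditive} to the family $(w_k)$.
\end{proof}

Let $\phi(s)=3s^2-2s^3$. This function maps $[0,1]$ onto itself, fixes
$0$ and $1$, and satisfies $\phi(1-s)=1-\phi(s)$. For $s\in[0,1]$ and
$z\in\{0,1\}$ we have
\begin{equation}\label{EQ: phi}
|\phi'(s)|\le6\,|s-z|,\qquad|\phi(s)-z|\le\tfrac98\,|s-z|.
\end{equation}
For $z\in\{0,1\}^\B$ we consider the potential
$$
\Phi_z(u)=\cut{(u-z)^2}^q,\qquad u\in\R^\B.
$$
It is convex, because the coordinates of $(u-z)^2$ are nonnegative convex
functions of $u$ and $\cut{\cdot}$ is a lattice seminorm. The seminorm
$\cut{\cdot}$ need not have any uniform convexity. Nevertheless, the
convexity of $\Phi_z$ controls the increments of $\phi$. The computation
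is modelled on the classical proof of the uniform convexity of
$p$-convex and $q$-concave lattices \cite[Theorem 1.f.1]{lt}.

\begin{lemma}\label{LEM: two points}
For $u,u'\in[0,1]^\B$ and $z\in\{0,1\}^\B$,
$$
\cut{\phi(u')-\phi(u)}^q\le(6\sqrt2)^q
\left(\frac{\Phi_z(u)+\Phi_z(u')}{2}-\Phi_z\Big(\frac{u+u'}{2}\Big)\right).
$$
\end{lemma}

\begin{proof}
Put $a=\frac{u+u'}{2}-z$, $d=\frac{|u'-u|}{2}$ and
$w=d\,(2a^2+d^2)^{1/2}$. Then
$$
\frac{(u-z)^2+(u'-z)^2}{2}=a^2+d^2=\big((a^2)^2+w^2\big)^{\frac12}.
$$
By the convexity of $\cut{\cdot}^q$ and Lemma \ref{LEM: cuts}.(b),
$$
\frac{\Phi_z(u)+\Phi_z(u')}{2}\ge\cut{a^2+d^2}^q\ge\cut{a^2}^q+\cut{w}^q
=\Phi_z\Big(\frac{u+u'}{2}\Big)+\cut{w}^q.
$$
In each coordinate, \eqref{EQ: phi} and the Cauchy--Schwarz inequality
give
$$
|\phi(u')-\phi(u)|\le6\int_{-d}^d|a+s|\,ds\le
12\,d\,\Big(a^2+\frac{d^2}{3}\Big)^{\frac12}\le6\sqrt2\,w,
$$
and the lemma follows.
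\end{proof}

As a consequence we get a substitute for Pisier's martingale cotype
inequality \cite{pisier}.

\begin{proposition}\label{PROP: martingale}
Let $(U_k)_{k=0}^t$ be a $[0,1]^\B$-valued martingale with respect to a
filtration $(\mathcal F_k)$ on a finite probability space, and let $z$ be
an $\mathcal F_0$-measurable random element of $\{0,1\}^\B$. Then
$$
\sum_{k=0}^{t-1}\E\,\cut{\phi(U_{k+1})-\phi(U_k)}^q\le
(6\sqrt2)^q\,\E\,\cut{(U_t-z)^2}^q.
$$
\end{proposition}

\begin{proof}
The conditional expectation of $\frac12(U_k+U_{k+1})$ given
$\mathcal F_k$ is $U_k$, and $z$ is $\mathcal F_k$-measurable. By
Jensen's inequality,
$\E\,\Phi_z\big(\frac12(U_k+U_{k+1})\big)\ge\E\,\Phi_z(U_k)$. So Lemma
\ref{LEM: two points} yields
$$
\E\,\cut{\phi(U_{k+1})-\phi(U_k)}^q\le
\frac{(6\sqrt2)^q}{2}\big(\E\,\Phi_z(U_{k+1})-\E\,\Phi_z(U_k)\big).
$$
Sum over $k$ and use that $\Phi_z\ge0$.
\end{proof}

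\section{Metric Markov cotype of $(q,2)$-concave operators}

We now prove the positive results. The passage from the martingale
inequality to \eqref{EQ: Markov cotype}, by averaging in time, follows
the proof of \cite[Theorem 1.5]{mn2}.

\begin{theorem}\label{THM: operators}
Let $T\colon F\to E$ be a $(q,2)$-concave operator from a Banach lattice
into a Banach space and let $C=C_{q,2}(T)$. The following statements
hold:
\begin{itemize}
\item[(a)] For every chain $(\xi_s)$ on $I$, every
$(x_i)_{i\in I}\subset F$ and every $t\ge1$ there is
$(y_i)_{i\in I}\subset E$ such that
$$
\E\Vert Tx_{\xi_0}-y_{\xi_0}\Vert^q+t\,\E\Vert y_{\xi_0}-y_{\xi_1}\Vert^q
\le\frac{(20C)^q}{t}\sum_{s=1}^t\E\Vert x_{\xi_s}-x_{\xi_0}\Vert^q.
$$

\item[(b)] If $\M$ has Markov type $q$ and $f$ is a Lipschitz map from a
subset of $\M$ into $F$, then $T\circ f$ has an extension
$g\colon\M\to E$ with $\Lip(g)\le20\,c\,C\,\tau_q(\M)\Lip(f)$, where $c$
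is the constant of Theorem \ref{THM: Ball}.
\end{itemize}
\end{theorem}

\begin{proof}
(a) By Proposition \ref{PROP: core}, $T$ factors through its core $Z$ by
operators of norms at most $C$ and $1$. So it suffices to show that
\eqref{EQ: Markov cotype} holds in $Z$ with $N=20$.

Let $(x_i)_{i\in I}\subset Z$ and take the notation of the previous
section. Write $A$ for the transition matrix of the chain and
$W=(\frac1t\sum_{s=1}^tD_s^q)^{1/q}$. For $0\le s\le t$ put
$$
h_i^s=\sum_{j\in I}(A^s)_{ij}\,z_j\in[0,1]^\B,\qquad
w_i^s=R\big(\phi(h_i^s)\big),
$$
and define
$$
y_i=\frac1t\sum_{s=1}^tw_i^s.
$$
Note that $w_i^0=x_i$.

We first estimate the distance between the two families. By Lemma
\ref{LEM: cuts}.(a) and \eqref{EQ: phi},
$$
\Vert x_i-w_i^s\Vert\le\cut{z_i-\phi(h_i^s)}\le\tfrac98\cut{z_i-h_i^s}
\le\tfrac98\sum_j(A^s)_{ij}\Vert x_i-x_j\Vert.
$$
From Jensen's inequality we get
\begin{equation}\label{EQ: approximation}
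\Vert x_{\xi_0}-w_{\xi_0}^s\Vert_q\le\tfrac98D_s,
\qquad\text{and so}\qquad
\Vert x_{\xi_0}-y_{\xi_0}\Vert_q\le\tfrac98W.
\end{equation}

Next we estimate the increments of $(y_i)$. The process
$U_k=h_{\xi_k}^{t-k}$, $0\le k\le t$, is a martingale for the natural
filtration of the chain, and $U_t=z_{\xi_t}$. Take $z=z_{\xi_0}$. The
coordinates of $U_t-z$ lie in $\{-1,0,1\}$, so
$$
\cut{(U_t-z)^2}=\cut{z_{\xi_t}-z_{\xi_0}}=\Vert x_{\xi_t}-x_{\xi_0}\Vert.
$$
Proposition \ref{PROP: martingale}, Lemma \ref{LEM: cuts}.(a) and the
stationarity of the chain give
\begin{equation}\label{EQ: increments}
\sum_{s=1}^t\big\Vert w_{\xi_0}^s-w_{\xi_1}^{s-1}\big\Vert_q^q\le
(6\sqrt2\,D_t)^q.
\end{equation}
For $i,j\in I$ we have
$$
t\,(y_i-y_j)=\sum_{s=1}^t(w_i^s-w_j^{s-1})+(x_j-w_j^t).
$$
Hence, by H\"older's inequality, \eqref{EQ: increments} and
\eqref{EQ: approximation},
$$
t\,\Vert y_{\xi_0}-y_{\xi_1}\Vert_q\le
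6\sqrt2\,t^{1-\frac1q}D_t+\tfrac98D_t\le
\big(6\sqrt2+\tfrac98\big)\,t^{1-\frac1q}D_t.
$$

Finally, $D_t\le D_s+D_{t-s}$ by stationarity, and $D_0=0$. Taking the
$\ell_q$-average over $s=1,\dots,t$ we obtain $D_t\le2W$. Therefore the
left hand side of \eqref{EQ: Markov cotype} is at most
$$
\Big(\big(\tfrac98\big)^q+\big(12\sqrt2+\tfrac94\big)^q\Big)W^q\le(20\,W)^q,
$$where the last step uses $q\ge2$ and
$(\frac98)^2+(12\sqrt2+\frac94)^2<400$.

(b) We have just seen that $N_q(Z)\le20$. By Theorem \ref{THM: Ball},
the composition of $f$ with the canonical map $F\to Z$ has an extension
$\M\to Z^{**}$ with Lipschitz constant at most
$20\,c\,C\,\tau_q(\M)\Lip(f)$. By Remark \ref{REM: lattices}.(b) and (c),
there is a norm one projection of $Z^{**}$ onto $Z$. Composing the
extension with this projection and with $\widetilde T$ we obtain $g$.
\end{proof}

Applying the theorem to the identity operator, and using Remark
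\ref{REM: lattices}.(b), we arrive at the extension theorem for lattices.

\begin{corollary}\label{COR: lattices}
Let $F$ be a Banach lattice of cotype $q$. Then
$N_q(F)\le20\,C_{q,2}(F)$, and
$$
e(\M,F)\le20\,c\,C_{q,2}(F)\,\tau_q(\M)
$$
for every metric space $\M$ of Markov type $q$. In particular,
$e(G,F)<\infty$ if $G$ is a Banach lattice of type $2$ and $F$ is a
Banach lattice of cotype $2$.
\end{corollary}

This applies with $q=2$ to $L\log L$ and to $L^{p,1}$ for $1<p<2$. It
also applies to $H^1$, which has an unconditional basis \cite{maurey2}
and so is isomorphic to a lattice. The extension then takes its values in
$H^1$, and not only in $L^1$.

A Banach space $E$ has \emph{local unconditional structure}, in the sense
of Gordon and Lewis, if and only if $E^{**}$ is isomorphic to a
complemented subspace of a Banach lattice, see \cite{fjt}. This lattice
need not have finite cotype, but Theorem \ref{THM: operators} makes no
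assumption on it.

\begin{corollary}\label{COR: lust}
A Banach space $E$ of cotype $q$ with local unconditional structure has
metric Markov cotype $q$. If moreover $E$ is complemented in $E^{**}$,
then $e(\M,E)<\infty$ for every $\M$ of Markov type $q$.
\end{corollary}

\begin{proof}
Take a Banach lattice $F$ and operators $J\colon E^{**}\to F$ and
$P\colon F\to E^{**}$ such that $PJ$ is the identity. Since $E^{**}$ has
cotype $q$, the operator $P$ is $(q,2)$-concave by Remark
\ref{REM: lattices}.(a). Given $(x_i)\subset E$, apply Theorem
\ref{THM: operators}.(a) to $P$ and $(Jx_i)$. We get points
$y_i\in E^{**}$ satisfying \eqref{EQ: Markov cotype} with
$N=20\,C_{q,2}(P)\Vert J\Vert$. By the principle of local reflexivity,
there is an operator of norm at most $2$ from the span of the $x_i$ and
the $y_i$ into $E$ which fixes every $x_i$. Hence $N_q(E)\le2N$. The
second assertion follows from Theorem \ref{THM: Ball}.
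\end{proof}

We end the section with an application to metric cotype. Mendel and Naor
\cite{mn1} proved that cotype $q$ is equivalent to inequality
\eqref{EQ: metric cotype} below, with some constant and some even $m$
depending on $n$. They showed that $m$ must be at least of order
$n^{1/q}$, proved that this order suffices for $K$-convex spaces and
asked whether it always does. According to \cite{openai}, the idea of
smoothing cuts by $\phi$ for this question appears in work of Cheng, Wang
and Xiang \cite{cwx}. With Lemma \ref{LEM: cuts} it gives a positive
answer for lattices, and so for their subspaces.

\begin{proposition}\label{PROP: metric cotype}
Let $F$ be a Banach lattice of cotype $q$ and let $m\ge n^{1/q}$ be a
multiple of $4$. Then every $f\colon\Z_m^n\to F$ satisfies
\begin{equation}\label{EQ: metric cotype}
\Big(\sum_{j=1}^n\big\Vert f\big(x+\tfrac m2e_j\big)-f(x)\big\Vert_q^q\Big)^{\frac1q}
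\le14\,C_{q,2}(F)\,m\,\Vert f(x+\varepsilon)-f(x)\Vert_q,
\end{equation}
where $x\in\Z_m^n$ and $\varepsilon\in\{-1,0,1\}^n$ are independent and
uniformly distributed.
\end{proposition}

\begin{proof}
Passing to the core of the identity, we can assume that
\eqref{EQ: superadditive} holds in $F$. We use the notation of the
previous section for the family $(f(x))_{x\in\Z_m^n}$. Let $\delta$ be
uniformly distributed in $\{-1,1\}^n$ and independent of $x$, and put
$\Delta=\Vert f(x+\delta)-f(x)\Vert_q$. Define
$$
h(x)=\E_\delta\,z_{x+\delta},\qquad
d_j(x)=\E_\delta\,\delta_jz_{x+\delta},\qquad
a(x)=|h(x)-z_x|,
$$
and $g(x)=R(\phi(h(x)))$. Then
$\cut{a(x)}\le\E_\delta\Vert f(x+\delta)-f(x)\Vert$, and so
$\Vert g(x)-f(x)\Vert_q\le\frac98\Delta$ by \eqref{EQ: phi}.

The vector $h(x)\pm d_j(x)$ is the average of $z_{x+\delta}$ given
$\delta_j=\pm1$. Thus it belongs to $[0,1]^\B$, and
\begin{equation}\label{EQ: faces}
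h(x)+d_j(x)=h(x+2e_j)-d_j(x+2e_j).
\end{equation}
In each coordinate we have $|d_j|\le\min\{h,1-h\}\le a$, and
$\sum_jd_j^2\le h(1-h)\le\frac14$ by Bessel's inequality. From
\eqref{EQ: phi},
$$
|\phi(h\pm d_j)-\phi(h)|\le6\int_0^{|d_j|}(a+s)\,ds\le9\,a\,|d_j|.
$$
For either choice of sign, Lemma \ref{LEM: cuts}.(b) now gives
$$
\sum_j\cut{\phi(h\pm d_j)-\phi(h)}^q\le\big(\tfrac92\cut{a}\big)^q.
$$
Together with \eqref{EQ: faces}, this shows that
$(\sum_j\Vert g(x+2e_j)-g(x)\Vert_q^q)^{1/q}\le9\Delta$. Going from $x$
to $x+\frac m2e_j$ in $\frac m4$ steps, we see that the left hand side of
\eqref{EQ: metric cotype} is at most
$\frac94(m+n^{1/q})\Delta\le\frac92m\Delta$.

It remains to check that
$\Delta\le3\Vert f(x+\varepsilon)-f(x)\Vert_q$. Independently for each
$j$, choose one of the triples $(\delta_j,0,0)$ and
$(\delta_j,\delta_j,-\delta_j)$ with probability $\frac12$ and permute it
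at random. This writes $\delta$ as a sum of three vectors, each uniformly
distributed in $\{-1,0,1\}^n$. The triangle inequality and the
translation invariance of the law of $x$ complete the proof.
\end{proof}

\section{Metric characterization of the Banach lattices of cotype $q$}

Our aim in this section is to reverse Corollary \ref{COR: lattices}. Two
auxiliary results are needed. The first one holds in every Banach space.

\begin{lemma}\label{LEM: finite cotype}
A Banach space with metric Markov cotype $q$ has finite cotype.
\end{lemma}

\begin{proof}
Suppose not. By the Maurey--Pisier theorem \cite{mp}, the space contains
uniformly isomorphic copies of the spaces $\ell_\infty^{2n}$, and these
copies are uniformly complemented because $\ell_\infty^{2n}$ is
injective. As a real space, $\ell_\infty^n(\C)$ is $\sqrt2$-isomorphic to
$\ell_\infty^{2n}$. So, by \eqref{EQ: complemented}, there is $N$ such
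that \eqref{EQ: Markov cotype} holds in $\ell_\infty^n(\C)$ for all $n$.

Let $m\ge3$, $\zeta=\exp(2\pi\mathrm{i}/m)$ and $\eta=|\zeta-1|$.
Consider the chain on $\Z_m^n$ whose steps are uniformly distributed
among the vectors $\pm e_k$, the family $f(x)=(\zeta^{x_k})_{k=1}^n$ and
the time $t=n$. Let $\nu_k$ be the number of moves in the coordinate $k$
during the first $n$ steps. Since $\E\,2^{\nu_k}=(1+\frac1n)^n\le3$,
there is a constant $c_q$ depending only on $q$ such that, for $s\le n$,
$$
D_s^q\le\eta^q\,\E\max_k\nu_k^q\le
\eta^q\big(n\,\E\,\nu_1^{2q}\big)^{\frac12}\le c_q\,\eta^q\sqrt n.
$$
Thus there is $g=(g_k)\colon\Z_m^n\to\ell_\infty^n(\C)$ with
$$
\E\Vert f(x)-g(x)\Vert^q+\sum_{k=1}^n\E\Vert g(x+e_k)-g(x)\Vert^q\le
c_qN^q\eta^q\sqrt n,
$$
where $x$ is uniformly distributed. Choose $m$ so large that the right
hand side is at most $2^{-q}$. The numbers
$\gamma_k=\E\,\zeta^{-x_k}g_k(x)$ then satisfy
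$|\gamma_k-1|\le\frac12$. Moreover,
$$
\E\,\zeta^{-x_k}\big(g_k(x+e_k)-g_k(x)\big)=(\zeta-1)\gamma_k,
$$
and so $\E\Vert g(x+e_k)-g(x)\Vert^q\ge(\eta/2)^q$ for every $k$. It
follows that $\sqrt n\le c_q(2N)^q$ for all $n$, a contradiction.
\end{proof}

The second result recovers concavity from the extension property.
Restricting a H\"older map to a net and symmetrizing its extension is a
device from \cite{jl} and \cite{naor1}. We symmetrize over a torus, which
gives an estimate for all multipliers and not only for characteristic
functions. This matters for $q=2$, where a lower $2$-estimate does not
imply cotype $2$. The error term is then absorbed by means of the core.

\begin{proposition}\label{PROP: converse}
Let $F$ be a Banach lattice of finite cotype. Suppose that there is
$K<\infty$ such that $e(\Hi^{(2/q)},F)<K$ for every finite dimensional
Hilbert space $\Hi$. Then $F$ is $(q,2)$-concave.
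\end{proposition}

\begin{proof}
By Remark \ref{REM: lattices}.(c), $F$ is Dedekind complete and
$r$-concave for some $r>q$. Put $M=C_{r,r}(F)$ and define $\delta$ and
$L$ by
$$
2M(2K+1)\,\delta^{\frac2r}=\tfrac12,\qquad
L=2M\delta^{\frac2r-\frac2q}.
$$
We will show that $C_{q,2}(F)\le4KL$.

Fix pairwise disjoint band projections $P_1,\dots,P_n$ on $F$ whose sum
is the identity. Let $F_\C$ be the complexification of $F$, with
$|y|=(|\mathrm{Re}\,y|^2+|\mathrm{Im}\,y|^2)^{1/2}$ and
$\Vert y\Vert=\Vert\,|y|\,\Vert$. For $a\in\C^n$ and $y\in F_\C$ write
$a\cdot y=\sum_ka(k)P_ky$, so that $|a\cdot y|=|a|\cdot|y|$. We consider
the core norm relative to these projections,
$$
\rho(x)=\sup\Big(\sum_j\Vert a_j\cdot x\Vert^q\Big)^{\frac1q},\qquad x\in F,
$$
where the supremum runs over the finite families $(a_j)\subset\R^n$ with
$\sum_ja_j(k)^2\le1$ for all $k$. It is subadditive, being a supremum of
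seminorms. For such a family we have
$\sum_j\Vert a_j\Vert_\infty^q\le\sum_j\Vert a_j\Vert_\infty^2\le n$, and
therefore
$$
\kappa=\sup\{\rho(x):x\in F,\ \Vert x\Vert\le1\}\le n^{\frac1q}<\infty.
$$
We claim that $\kappa\le4KL$.

Let $x\in F$ with $\Vert x\Vert\le1$. By $r$-concavity,
$$
\Big(\sum_j\Vert a_j\cdot x\Vert^r\Big)^{\frac1r}\le
M\max_k\Big(\sum_j|a_j(k)|^r\Big)^{\frac1r}
$$
for every finite family $(a_j)\subset\R^n$. That is, $a\mapsto a\cdot x$
is $r$-summing on $\ell_\infty^n$ with constant $M$. Pietsch's domination
theorem \cite[Theorem 2.12]{djt} provides a probability on
$\{1,\dots,n\}$ dominating this operator. Let $\lambda$ be the average of
this probability and the uniform one. Then $\lambda$ has full support and
$\Vert a\cdot x\Vert\le2^{1/r}M\Vert a\Vert_{L^r(\lambda)}$ for all
$a\in\C^n$.

Let $\Hi=L^2(\lambda;\C)$, regarded as a real Hilbert space. It contains
the torus $\mathbb T^n$, on which we define $f(\omega)=\omega\cdot x$.
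Since $|\omega-\omega'|\le2$ coordinatewise,
\begin{equation}\label{EQ: Holder}
\Vert f(\omega)-f(\omega')\Vert\le
2M\,\Vert\omega-\omega'\Vert_\Hi^{\frac2r},
\qquad\omega,\omega'\in\mathbb T^n.
\end{equation}
Take a maximal subset $S\subset\mathbb T^n$ whose points are at mutual
distance at least $\delta$ in $\Hi$. As $r>q$, the restriction of $f$ to
$S$ is $\frac2q$-H\"older with constant $L$. Extending its real and
imaginary parts separately, we get a map $g\colon\mathbb T^n\to F_\C$
which agrees with $f$ on $S$ and is $\frac2q$-H\"older with constant
$2KL$. Every point of $\mathbb T^n$ is within distance $\delta$ of $S$,
so \eqref{EQ: Holder} gives
$$
\Vert g(\omega)-f(\omega)\Vert\le
2KL\,\delta^{\frac2q}+2M\delta^{\frac2r}=\tfrac12,
\qquad\omega\in\mathbb T^n.
$$

Now integrate with respect to the Haar probability and put
$$
y=\int_{\mathbb T^n}\overline\omega\cdot g(\omega)\,d\omega\in F_\C.
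$$
Since $\overline\omega\cdot f(\omega)=x$, we have
$\Vert y-x\Vert\le\frac12$. For $\theta\in\mathbb T^n$, the invariance of
the measure shows that
$$
(\theta-1)\cdot y=\int_{\mathbb T^n}\overline\omega\cdot
\big(g(\theta\omega)-g(\omega)\big)\,d\omega,
$$
and so
$\Vert(\theta-1)\cdot y\Vert\le2KL\,\Vert\theta-1\Vert_\Hi^{2/q}$. For
every $a\in[-1,1]^n$ there is $\theta\in\mathbb T^n$ with
$|\theta-1|=|a|$. Hence $y_0=\mathrm{Re}\,y$ satisfies
$$
\Vert a\cdot y_0\Vert^q\le\Vert a\cdot y\Vert^q\le(2KL)^q\int a^2\,d\lambda.
$$
Summing over a family with $\sum_ja_j^2\le1$ we obtain
$\rho(y_0)\le2KL$. As $\Vert x-y_0\Vert\le\frac12$,
$$
\rho(x)\le\rho(y_0)+\rho(x-y_0)\le2KL+\frac\kappa2.
$$
Thus $\kappa\le2KL+\frac\kappa2$, and the claim follows because $\kappa$
is finite.

Finally, let $x_1,\dots,x_m\in F$ with $x=(\sum|x_j|^2)^{1/2}\not=0$, and
let $\varepsilon>0$. Identify $F_x$ with $C(\Omega)$, so that
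$\sum x_j^2=1$. Since $F$ is Dedekind complete, $\Omega$ is extremally
disconnected. So it has a partition into nonempty clopen sets
$\Omega_1,\dots,\Omega_n$ on each of which every $x_j$ has oscillation at
most $\varepsilon$. Choose $t_k\in\Omega_k$ and set $a_j(k)=x_j(t_k)$.
For $k\ge2$ let $P_k$ be the projection of $F$ onto the band generated by
$\chi_{\Omega_k}$, and let $P_1$ be the projection complementary to
$P_2+\dots+P_n$. Then $P_kx=\chi_{\Omega_k}$ and $\sum_ja_j(k)^2=1$ for
all $k$, and $|x_j-a_j\cdot x|\le\varepsilon x$ for all $j$. By the
claim,
$$
\Big(\sum_{j=1}^m\Vert x_j\Vert^q\Big)^{\frac1q}\le
\big(4KL+m^{\frac1q}\varepsilon\big)\Vert x\Vert.
$$
Letting $\varepsilon\to0$ completes the proof.
\end{proof}

We can now state the full characterization.

\begin{theorem}\label{THM: characterization}
Let $2\le q<\infty$. For a Banach lattice $F$ the following statements
are equivalent:
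\begin{itemize}
\item[(a)] $F$ has cotype $q$.

\item[(b)] $F$ has metric Markov cotype $q$.

\item[(c)] $F$ has finite cotype and $e(\M,F)<\infty$ for every metric
space $\M$ of Markov type $q$.

\item[(d)] $F$ has finite cotype and
$e\big(\ell_2^{(2/q)},F\big)<\infty$.
\end{itemize}
\end{theorem}

\begin{proof}
(a) $\Rightarrow$ (b) is contained in Corollary \ref{COR: lattices}.

(b) $\Rightarrow$ (c) By Lemma \ref{LEM: finite cotype}, $F$ has finite
cotype. So it is complemented in $F^{**}$ by Remark
\ref{REM: lattices}.(c), and Theorem \ref{THM: Ball} applies.

(c) $\Rightarrow$ (d) The space $\ell_2^{(2/q)}$ has Markov type $q$.

(d) $\Rightarrow$ (a) Every finite dimensional Hilbert space $\Hi$ embeds
isometrically into $\ell_2$, and so
$e(\Hi^{(2/q)},F)\le e(\ell_2^{(2/q)},F)$. By Proposition
\ref{PROP: converse}, $F$ is $(q,2)$-concave. Hence it has cotype $q$ by
Remark \ref{REM: lattices}.(b).
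\end{proof}

For Lipschitz maps the domain in (d) can be replaced by any infinite
dimensional Banach space.

\begin{corollary}\label{COR: Maurey}
For a Banach lattice $F$ of finite cotype the following statements are
equivalent:
\begin{itemize}
\item[(a)] $F$ has cotype $2$.

\item[(b)] $e(G,F)<\infty$ for every Banach lattice $G$ of type $2$.

\item[(c)] $e(\ell_2,F)<\infty$.

\item[(d)] $e(E,F)<\infty$ for some infinite dimensional Banach space
$E$.
\end{itemize}
\end{corollary}

\begin{proof}
Corollary \ref{COR: lattices} gives (a) $\Rightarrow$ (b), and (b)
$\Rightarrow$ (c) $\Rightarrow$ (d) are immediate. Assume (d). By
Dvoretzky's theorem, every finite dimensional Hilbert space $\Hi$ is
$2$-isomorphic to a subspace of $E$, so $e(\Hi,F)\le2\,e(E,F)$. Then (a)
follows from Proposition \ref{PROP: converse} with $q=2$ and Remark
\ref{REM: lattices}.(b).
\end{proof}

\begin{thebibliography}{99}

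\bibitem{ball} K. Ball, \emph{Markov chains, Riesz transforms and
Lipschitz maps}, Geom. Funct. Anal. \textbf{2} (1992), 137--172.

\bibitem{cwx} Cheng, Wang and Xiang, work on sharp metric cotype, 2026,
as cited in \cite{openai}.

\bibitem{ds} O. Delgado and E. A. S\'anchez P\'erez, \emph{Optimal domain
of $q$-concave operators and vector measure representation of $q$-concave
Banach lattices}, arXiv preprint, November 2015.

\bibitem{djt} J. Diestel, H. Jarchow and A. Tonge, \emph{Absolutely
Summing Operators}, Cambridge University Press, Cambridge, 1995.

\bibitem{fj} T. Figiel and W. B. Johnson, \emph{A uniformly convex Banach
space which contains no $\ell_p$}, Compositio Math. \textbf{29} (1974),
179--190.

\bibitem{fjt} T. Figiel, W. B. Johnson and L. Tzafriri, \emph{On Banach
lattices and spaces having local unconditional structure, with
applications to Lorentz function spaces}, J. Approx. Theory \textbf{13}
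(1975), 395--412.

\bibitem{jl} W. B. Johnson and J. Lindenstrauss, \emph{Extensions of
Lipschitz mappings into a Hilbert space}, Contemp. Math. \textbf{26}
(1984), 189--206.

\bibitem{kalton} N. J. Kalton, \emph{The uniform structure of Banach
spaces}, Math. Ann. \textbf{354} (2012), 1247--1288.

\bibitem{lt} J. Lindenstrauss and L. Tzafriri, \emph{Classical Banach
Spaces II}, Springer, Berlin, 1979.

\bibitem{maurey1} B. Maurey, \emph{Un th\'eor\`eme de prolongement},
C. R. Acad. Sci. Paris S\'er. A \textbf{279} (1974), 329--332.

\bibitem{maurey2} B. Maurey, \emph{Isomorphismes entre espaces $H_1$},
Acta Math. \textbf{145} (1980), 79--120.

\bibitem{mp} B. Maurey and G. Pisier, \emph{S\'eries de variables
al\'eatoires vectorielles ind\'ependantes et propri\'et\'es
g\'eom\'etriques des espaces de Banach}, Studia Math. \textbf{58} (1976),
45--90.

\bibitem{mn1} M. Mendel and A. Naor, \emph{Metric cotype}, Ann. of Math.
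(2) \textbf{168} (2008), 247--298.

\bibitem{mn2} M. Mendel and A. Naor, \emph{Spectral calculus and
Lipschitz extension for barycentric metric spaces}, Anal. Geom. Metr.
Spaces \textbf{1} (2013), 163--199.

\bibitem{naor1} A. Naor, \emph{A phase transition phenomenon between the
isometric and isomorphic extension problems for H\"older functions
between $L_p$ spaces}, Mathematika \textbf{48} (2001), 253--271.

\bibitem{naor2} A. Naor, \emph{De-H\"oldering factorization},
arXiv:2609.07564, 2026.

\bibitem{npss} A. Naor, Y. Peres, O. Schramm and S. Sheffield,
\emph{Markov chains in smooth Banach spaces and Gromov-hyperbolic metric
spaces}, Duke Math. J. \textbf{134} (2006), 165--197.

\bibitem{openai} OpenAI, \emph{Metric Markov cotype two of $\ell_1$},
preprint, October 2026, \texttt{github.com/openai/math}.

\bibitem{pisier} G. Pisier, \emph{Martingales with values in uniformly
convex spaces}, Israel J. Math. \textbf{20} (1975), 326--350.

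\bibitem{reisner} S. Reisner, \emph{Operators which factor through convex
Banach lattices}, Canad. J. Math. \textbf{32} (1980), 1482--1500.

\end{thebibliography}

\end{document}
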